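\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbf R}
\newcommand{\ep}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\cl}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\dpr}[2]{\langle #1,#2\rangle}

\title[Asymptotic stability of Whitham solitary waves]{Asymptotic stability of small solitary waves in the full-dispersion Whitham equation, beyond wave breaking}
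\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the small amplitude solitary waves of the Whitham equation, and of a class of Whitham type equations, are orbitally and asymptotically stable under all small $L^2$ perturbations. Nothing is assumed about the lifespan or the higher norms of the solution. Since such perturbations can destroy smoothness, we first construct global entropy solutions for arbitrary $L^2$ data, with a uniform height bound at positive times. The stability theorem holds for every entropy solution.
\end{abstract}
\maketitle

\section{Introduction}
Whitham's model for water waves \cite{W},
\begin{equation}\label{Wh}
u_t+(Lu+u^2)_x=0,\qquad \widehat{Lu}(k)=\sqrt{\frac{\tanh k}{k}}\,\hat u(k),
\end{equation}
couples the Burgers nonlinearity to the exact phase speed of linear gravity waves. On long scales it resembles the KdV equation and has solitary waves. On short scales it resembles the Burgers equation, and smooth solutions can break \cite{Hur,SaW}. A theory of stability for all time has to accommodate both features.

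We consider, more generally,
\begin{equation}\label{eq}
u_t+(Lu+n(u))_x=0,\qquad Lu=K*u,\qquad x\in\R,\ t>0,
\end{equation}
and write $m$ for the symbol of $L$. A solitary wave is a solution $\phi(x-\nu t)$ with $0\ne\phi\in H^1(\R)$, so that
\begin{equation}\label{TW}
(\nu-L)\phi=n(\phi).
\end{equation}

Small solitary waves were first constructed by Ehrnstr\"om, Groves and Wahl\'en \cite{EGW}. They proved that their set of minimizers is conditionally stable, that is, stable for as long as the solution exists and obeys an a priori bound in a stronger norm. Stefanov and Wright \cite{SW} constructed small waves by the implicit function theorem, proved their spectral stability, and left orbital stability open. Waves of large amplitude were found in \cite{TWW,ENW}, and Cadiot \cite{Cad} gave a computer-assisted proof of spectral stability for a wave outside the perturbative regime. For the Fornberg--Whitham equation, where $K=\frac12e^{-|x|}$, Deng, Lafortune and Liu \cite{DLL} recently proved orbital stability of a range of waves in a mixed $L^2$--$L^\infty$ sense; compare \cite{LLW}. Asymptotic stability is well understood for KdV \cite{PW,MM,MV}. Among quasilinear models, it is known at the linear level for water waves \cite{PS} and conditionally for the Euler--Poisson system on the line \cite{BCM}. For \eqref{Wh}, we know of no unconditional nonlinear stability theorem and of no asymptotic stability theorem.

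One obstacle is the lack of global solutions. Entropy solutions have been constructed when $K'\in L^1$ \cite{GN,MX} and for the Burgers--Hilbert equation \cite{BN}. In those cases $\p_xL$ is bounded on $L^2$. In \eqref{Wh} it has order $\frac12$, and the existence of global entropy solutions is raised as a question in \cite[Section 8]{SaW}.

In this article we construct such solutions and prove orbital and asymptotic stability among them. There are three steps. First, we show that an entropy solution which is close to a Lipschitz function in $L^2$ is close to it uniformly. This combines an interaction estimate of the kind used in \cite{GP,GJO} with De Giorgi's iteration, which was applied to conservation laws by Silvestre \cite{Sil}. Second, shocks dissipate both of the conserved quantities in the energy method of \cite{GSS,We}. However, the resulting gain in the Lyapunov functional is linear in the lost momentum, while the cost is only quadratic. Third, we prove a virial estimate in the spirit of Martel and Merle \cite{MM}. As in Mourre's theory \cite{Mou}, the virial form is positive up to a compact operator. We remove that operator by a finite rank correction, using the absence of embedded eigenvalues. For small waves, this absence is deduced from an identity of Martel \cite{Mar} for KdV.

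\subsection{Assumptions and main results}
The first two assumptions suffice for the existence theory.

\begin{assumption}\label{a1}
$n\in C^3(\R)$, $n(0)=n'(0)=0$, and $0<n_-\le n''\le n_+<\infty$.
\end{assumption}

\begin{assumption}\label{a2}
$K$ is even, locally absolutely continuous on $(0,\infty)$, and vanishes at infinity. The function $\kappa:=-K'$ satisfies $|\kappa(r)|\le C_0r^{-3/2}e^{-\beta r}$ for $r>0$, where $\beta>0$.
\end{assumption}

For stability we add a third.

\begin{assumption}\label{a3}
$\kappa\ge0$ on $(0,\infty)$ and $\int_\R K=1$.
\end{assumption}

All three hold for \eqref{Wh}. Indeed, by \cite[Section 2]{EW}, Whitham's kernel decreases on $(0,\infty)$, differs from $(2\pi|x|)^{-1/2}$ by a smooth function, and decays exponentially together with its derivative. They also hold for the Fornberg--Whitham equation.

The operator $A:=\p_xL$ acts on bounded Lipschitz functions by
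\begin{equation}\label{A}
Af(x)=\int_0^\infty\kappa(r)\,[f(x+r)-f(x-r)]\,dr.
\end{equation}
We write $A=A_\rho+A^\rho$, where $A_\rho$ is the part of the integral with $r<\rho$. The remainder $A^\rho$ has norm $O(\rho^{-1/2})$ on every $L^p$. Our definition is the usual one for balance laws, with the source taken as a principal value.

\begin{definition}\label{def}
An entropy solution of \eqref{eq} with datum $u_0$ is a weakly continuous map $u:[0,\infty)\to L^2(\R)$ such that $u(t)\to u_0$ in $L^2$ as $t\to0$, $u$ is bounded on $I\times\R$ for each compact $I\subset(0,\infty)$, and
\begin{equation}\label{ent}
\iint \eta(u)\varphi_t+q(u)\varphi_x\ \ge\ \liminf_{\rho\to0}\iint\varphi\,\eta'(u)\,A^\rho u.
\end{equation}
Here $\eta\in C^{2,1}_{loc}(\R)$ is any convex function, $q'=\eta'n'$, and $\varphi\ge0$ is any Lipschitz function with compact support in $(0,\infty)\times\R$.
\end{definition}

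The choices $\eta=\pm u$ show that $u$ solves \eqref{eq} in the sense of distributions.

We next recall the waves of \cite{SW}. Set $m_*=-\frac12m''(0)=\frac12\int x^2K\,dx$. Under Assumptions \ref{a1}--\ref{a3}, the symbol $m$ is smooth and even, tends to zero at infinity, and satisfies $m(k)<m(0)=1$ for $k\neq0$. Thus \cite[Theorem 1]{SW} applies. For small $\ep>0$, it provides even solutions of \eqref{TW} of the form
\begin{equation}\label{small}
\phi(x)=\ep^2W_\ep(\ep x),\quad \nu=1+m_*\ep^2,\quad \|W_\ep-W_0\|_{H^1}\le C\ep^2,\quad W_0=\frac{3m_*}{n''(0)}\sech^2\frac x2.
\end{equation}
Moreover, it is proved in \cite[Section 3.3]{SW} that $\cl:=\nu-L-n'(\phi)$ has the following property on $L^2(\R)$.
\begin{itemize}
\item[(S1)] $\cl$ has exactly one negative eigenvalue, counted with multiplicity, $\ker\cl=\spn\{\phi'\}$, and $\dpr{\cl^{-1}\phi}{\phi}<0$.
\end{itemize}
Under (S1), $\phi=\phi_\nu$ lies on a local branch $\phi_c$ of even solitary waves of speed $c$; see Lemma \ref{basic}. Our main result is the following.

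\begin{theorem}\label{main}
Suppose that Assumptions \ref{a1}--\ref{a3} hold. There is $\ep_0>0$ such that each wave \eqref{small} with $0<\ep<\ep_0$ is stable in the following sense. There is $C>0$, and for every $d>0$ and $\sigma\in(1,\nu)$ there is $\delta_0>0$, such that every entropy solution with
$$\delta:=\|u_0-\phi\|_{L^2}\le\delta_0$$
satisfies \textup{(i)} and \textup{(ii)} for some Lipschitz function $y(t)$.
\begin{enumerate}
\item[(i)] \textup{(Orbital stability.)}
$$\sup_{t\ge0}\|u(t)-\phi(\cdot-y(t))\|_{L^2(\R)}\le C\delta,\qquad \sup_{t\ge1}\|u(t)-\phi(\cdot-y(t))\|_{L^\infty(\R)}\le d.$$
\item[(ii)] \textup{(Asymptotic stability.)} There is $c_+$ with $|c_+-\nu|\le C\delta$ such that, as $t\to\infty$, $y(t)/t\to c_+$ and
$$\|u(t)-\phi_{c_+}(\cdot-y(t))\|_{(L^2\cap L^\infty)(x>\sigma t)}\to0.$$
\end{enumerate}
\end{theorem}

The next theorem shows that this covers every initial datum near $\phi$, and every classical solution throughout its lifespan.

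\begin{theorem}\label{exist}
Suppose that Assumptions \ref{a1} and \ref{a2} hold. For every $u_0\in L^2(\R)$ there is an entropy solution of \eqref{eq}. Every entropy solution satisfies
\begin{equation}\label{bounds}
\|u(t)\|_{L^2}\le\|u_0\|_{L^2},\qquad \|u(t)\|_{L^\infty}\le C\big(1+\|u_0\|_{L^2}+t^{-1}\big),\qquad t>0,
\end{equation}
with $C=C(n_\pm,C_0,\beta)$. It coincides on $[0,T]$ with any solution in $C([0,T];H^2)$ that has the same datum.
\end{theorem}

Small amplitude is needed only to check (S1) and one more linear condition.
\begin{itemize}
\item[(S2)] The equation $\p_x\cl f=i\omega f$ has no nonzero solution $f\in L^2$ with $\omega\in\R\setminus\{0\}$.
\end{itemize}

\begin{theorem}\label{crit}
Suppose that Assumptions \ref{a1}--\ref{a3} hold. Let $\phi$ be an even solitary wave, of any amplitude, with $\nu>1$ and $\max n'(\phi)<\nu$. Then \textup{(S1)} implies conclusion \textup{(i)} of Theorem \ref{main}. Together, \textup{(S1)} and \textup{(S2)} imply conclusion \textup{(ii)} as well.
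\end{theorem}

\noindent{\bf Remarks:}
\begin{enumerate}
\item Weak solutions cannot be avoided. By Proposition \ref{break}, there are smooth data arbitrarily close to $\phi$ in $L^2\cap L^\infty$ whose classical solutions break down by time $1$.
\item For \eqref{Wh}, the condition $\max n'(\phi)<\nu$ reads $\max\phi<\nu/2$. It excludes the highest wave.
\item Our assumptions are more restrictive than those under which \cite{SW} proves spectral stability. The global condition on $n''$ is mild: any $C^3$ nonlinearity with $n(0)=n'(0)=0<n''(0)$ can be modified away from $0$ to satisfy it, without changing the small waves.
\item We do not prove that entropy solutions are unique after breaking. The stability theorems hold for all of them. We make no claim about stability in $H^1$.
\end{enumerate}

\subsection{Conventions}
We write $\|\cdot\|$ and $\dpr{\cdot}{\cdot}$ for the norm and inner product of $L^2(\R)$, and $\Delta_hf=f(\cdot+h)-f$ for differences in $x$. The square $\{|t-t_0|<s,\ |x-x_0|<s\}$ is denoted by $B_s(t_0,x_0)$, or simply $B_s$.

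By \eqref{A}, $km(k)=2\int_0^\infty\kappa(r)\sin(kr)\,dr$. Hence $|m(k)|\le C(1+|k|)^{-1/2}$, so $L$ gains half a derivative. Set $J(x)=-xK'(x)\in L^1$. For Lipschitz $w$, the commutator $[A,w]$ has the kernel
\begin{equation}\label{comm}
J(x-x')\frac{w(x)-w(x')}{x-x'},\qquad\text{so}\qquad \|[A,w]\|_{L^p\to L^p}\le\|J\|_{L^1}\|w'\|_{L^\infty}.
\end{equation}
The same bound holds for $A_\rho$ and $A^\rho$. Under Assumption \ref{a3}, both $K$ and $J$ are even probability densities.

\section{Existence of entropy solutions}
In this section only Assumptions \ref{a1} and \ref{a2} are in force.

\subsection{The entropy inequality in difference form}
For $r>0$ put $a=u(t,x)$, $b=u(t,x+r)$ and
\begin{align*}
P_r&=\tfrac12(b-a)\big(\eta'(b)-\eta'(a)\big),\\
T_r&=\tfrac12(b-a)\big(\eta'(a)+\eta'(b)\big)-\eta(b)+\eta(a)=\tfrac12\int_a^b(\xi-a)(b-\xi)\eta'''(\xi)\,d\xi.
\end{align*}
Then $(b-a)\eta'(a)=\Delta_r\eta(u)+T_r-P_r$ and $(b-a)\eta'(b)=\Delta_r\eta(u)+T_r+P_r$. A summation by parts, familiar from central difference schemes \cite{Tad}, gives
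\begin{multline*}
\int\varphi\,\eta'(u)[u(x+r)-u(x-r)]\,dx\\
=\int-\eta(u)[\varphi(x+r)-\varphi(x-r)]+P_r\Delta_r\varphi+T_r[\varphi(x)+\varphi(x+r)]\,dx.
\end{multline*}
Consequently, for any $\rho\in(0,\infty]$, the inequality \eqref{ent} is equivalent to
\begin{multline}\label{ent2}
\iint\eta(u)(\varphi_t+A_\rho\varphi)+q(u)\varphi_x\ \ge\ \iint\varphi\,\eta'(u)A^\rho u\\
+\int_0^\rho\kappa(r)\iint P_r\Delta_r\varphi+T_r[\varphi+\varphi(\cdot+r)]\,dx\,dt\,dr,
\end{multline}
provided that the last integral converges absolutely. The term with $P_r$ always does, and $T_r=0$ when $\eta$ is quadratic. In general $T_r=O(|\Delta_ru|^3)$. This cubic cancellation is what makes the next lemma possible.

\begin{lemma}\label{DG}
Let $M\ge1$ and $s,d\in(0,1]$. There are $C,\delta>0$, depending only on $M,s,d,n_\pm,C_0,\beta$, with the following property. Let $u$ be an entropy solution with $|u|\le M$ for $|t-t_0|<s$, where $t_0>s$. Then, for squares centered at any $(t_0,x_0)$:
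\begin{enumerate}
\item[(a)] $\iint_{B_{s/4}}|\Delta_hu|^4\le Ch^{3/4}$ for all $h>0$;
\item[(b)] for either sign and any $\lambda\in\R$, if $|B_s\cap\{\pm u>\lambda\}|\le\delta$, then $\pm u\le\lambda+d$ a.e.\ in $B_{s/4}$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{app}. Part (a) uses only the quadratic entropy. It gives $\iint|T_r|\le Cr^{9/16}$ on compact sets. Since $\frac9{16}>\frac12$, the inequality \eqref{ent2} holds for all the entropies in Definition \ref{def}. Part (b) has the following consequence.

\begin{corollary}\label{unif}
Given $M,\Lambda,d>0$, there is $\delta>0$ with the following property. Let $u$ be an entropy solution with $|u|\le M$ for $|t-t_0|<\frac12$, where $t_0\ge1$. Let $\bar u$ be $\Lambda$-Lipschitz on $B_{1/2}=B_{1/2}(t_0,x_0)$. If $\|u-\bar u\|_{L^2(B_{1/2})}\le\delta$, then $|u(t_0,x)-\bar u(t_0,x)|\le d$ for a.e.\ $x$ with $|x-x_0|<\frac14$.
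\end{corollary}

\begin{proof}
Take $d\le1$. Choose $s=s(\Lambda,d)\le\frac14$ so that $\bar u$ oscillates by at most $d/4$ on each square $B_s\subset B_{1/2}$. By Chebyshev's inequality, Lemma \ref{DG}(b) applies to such a square with $\lambda=\sup_{B_s}(\pm\bar u)+d/4$ and with $d/4$ in place of $d$. Thus $|u-\bar u|\le d$ a.e.\ in $B_{1/4}$. Weak continuity gives the bound at $t=t_0$.
\end{proof}

\subsection{Momentum, relative entropy and energy}
Let $N(u)=\int_0^un$ and
$$\cP(u)=\tfrac12\|u\|^2,\qquad \cE(u)=\tfrac12\dpr{Lu}{u}+\int N(u)\,dx.$$
Since $\dpr{\varphi u}{A^\rho u}=-\frac12\dpr{[A^\rho,\varphi]u}{u}$, the entropy $u^2/2$ produces a measure $\mu\ge0$ on $(0,\infty)\times\R$ such that
\begin{equation}\label{mu}
\iint\tfrac12u^2\varphi_t+q(u)\varphi_x+\tfrac12\int\dpr{[A,\varphi]u}{u}\,dt=\int\varphi\,d\mu,\qquad q(u)=\int_0^u\xi n'(\xi)\,d\xi.
\end{equation}
By \eqref{comm} and a cutoff argument, \eqref{mu} extends to bounded Lipschitz $\varphi$ with compact support in time. Hence $\cP(u(t))$ agrees a.e.\ with a nonincreasing function, and the total mass of $\mu$ is at most $\cP(u_0)$. Weak lower semicontinuity gives the first bound in \eqref{bounds}.

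Call $t_0\ge0$ a \emph{regular time} if $u$ is right continuous at $t_0$ in the $L^2$ norm. The time $0$ is regular by definition. Almost every $t_0$ satisfies $\|u(t)\|\le\|u(t_0)\|$ for all $t>t_0$, and is therefore regular by weak continuity. The differential inequalities below can be integrated between regular times. When the functional is weakly lower semicontinuous, the final time may be arbitrary.

We next record the relative entropy identity, in the manner of \cite{Daf}. On some time interval, let $\bar u$ be Lipschitz in $t$ with values in $L^2$, and bounded in $H^2$. Put
\begin{gather*}
v=u-\bar u,\qquad f=-\bar u_t-(L\bar u+n(\bar u))_x,\\
\fq=\int_{\bar u}^u(\xi-\bar u)n'(\xi)\,d\xi,\qquad \fr=n(u)-n(\bar u)-n'(\bar u)v.
\end{gather*}
Let $w(t,x)$ be bounded and Lipschitz. Expand $v^2=u^2-2u\bar u+\bar u^2$, use \eqref{mu} for the first term, and test \eqref{eq} against $w\bar u$ for the second. This gives, as distributions in $t$,
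\begin{equation}\label{rel}
\frac d{dt}\int wv^2=\int\big(w_tv^2+2w_x\fq-2w\bar u_x\fr+2wfv\big)\,dx+\dpr{[A,w]v}{v}-2\mu[w],
\end{equation}
where $\mu[w]$ is the projection of $w\mu$ to the time axis. If $\bar u$ solves \eqref{eq}, then $w=1$ and Gronwall's inequality give
\begin{equation}\label{ws}
\|u(t)-\bar u(t)\|\le e^{n_+\|\bar u_x\|_{L^\infty}(t-t_0)}\|u(t_0)-\bar u(t_0)\|,\qquad t\ge t_0,\quad t_0\text{ regular}.
\end{equation}

The next lemma replaces conservation of energy.

\begin{lemma}\label{ham}
Let $u$ be an entropy solution with $n'(u)\le\nu_1$ on $I\times\R$, where $I\subset(0,\infty)$ is an open interval and $\nu_1>0$. Then $\frac d{dt}[\nu_1\cP(u)-\cE(u)]\le0$ in $\mathcal D'(I)$.
\end{lemma}

\begin{proof}
Define $\eta$ by $\eta(0)=\eta'(0)=0$ and $\eta''=(\nu_1-n')_+$, and take $q(0)=0$. On the range of $u$ we have $\eta(u)=\nu_1u^2/2-N(u)$. Fix $0\le\theta\in C_c^\infty(I)$ and let $\chi\in C_c^\infty(\R)$, $0\le\chi\le1$. Below, $C$ is independent of $\chi$ and $\rho$. By \eqref{ent} with $\varphi=\theta\chi$, and by \eqref{comm},
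\begin{equation}\label{h1}
\iint\theta'\chi\,\eta(u)\ge\liminf_{\rho\to0}\Big(-\int\theta\,\dpr{n(u)}{\chi A^\rho u}\,dt\Big)-C\|\chi'\|_{L^\infty}.
\end{equation}
Let $L^\rho$ be convolution with $K(\max(|x|,\rho))$, so that $A^\rho=\p_xL^\rho$. The operator $\mathcal B=\frac12(\chi L^\rho+L^\rho\chi)$ is symmetric and maps $L^2$ to $H^1$. Mollifying \eqref{eq} in time, we find
$$\frac d{dt}\,\frac12\dpr{\mathcal Bu}{u}=\dpr{n(u)}{\p_x\mathcal Bu}+\frac12\dpr{[A,\mathcal B]u}{u}.$$
Here
$$\p_x\mathcal B=\chi A^\rho+\tfrac12\chi'L^\rho+\tfrac12[A^\rho,\chi],\qquad [A,\mathcal B]=\tfrac12\big([A,\chi]L^\rho+L^\rho[A,\chi]\big).$$
So the derivative equals $\dpr{n(u)}{\chi A^\rho u}+O(\|\chi'\|_{L^\infty})$. Insert this in \eqref{h1}. Since $L^\rho\to L$ in norm,
$$\int\theta'\Big(\int\chi\,\eta(u)\,dx-\tfrac12\dpr{\chi u}{Lu}\Big)dt\ge-C\|\chi'\|_{L^\infty}.$$
Now let $\chi\to1$ with $\|\chi'\|_{L^\infty}\to0$.
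\end{proof}

\subsection{Proof of Theorem \ref{exist}}
The last assertion of the theorem follows from \eqref{ws}. It remains to prove the height bound and existence.

\subsubsection{The height bound}
Fix $t_0>0$ and $I=[t_0/2,3t_0/2]$. The function $g(t)=\dist(t,\p I)\|u(t)\|_{L^\infty}$ is bounded on $I$, and we may assume that it is not identically zero. Choose $t_*$ with $g(t_*)\ge\frac12\sup_Ig$. Set $\tau=\dist(t_*,\p I)$ and $H=4\|u(t_*)\|_{L^\infty}$. Then $|u|\le H$ for $|t-t_*|\le\tau/2$.

Suppose that $H\tau\ge2$ and $H\ge C_1(1+\|u_0\|)$, where $C_1\ge1$. The function $\tilde u(t,x)=H^{-1}u(t/H,x)$ is an entropy solution for the nonlinearity $H^{-2}n(H\,\cdot)$ and the kernel $K/H$. These satisfy Assumptions \ref{a1} and \ref{a2} with the same constants. In the strip $|t-Ht_*|<1$ we have $|\tilde u|\le1$, and the set where $|\tilde u|>\frac1{16}$ has measure at most $512/C_1^2$. If $C_1$ is large, Lemma \ref{DG}(b) with $M=s=1$ and $\lambda=d=\frac1{16}$ gives $\|\tilde u(Ht_*)\|_{L^\infty}\le\frac18$. But this norm equals $\frac14$.

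Hence $g(t_*)=H\tau/4\le\frac12+C_1t_0(1+\|u_0\|)$. Since $\frac{t_0}2\|u(t_0)\|_{L^\infty}\le2g(t_*)$, this proves \eqref{bounds}.

\subsubsection{Construction of solutions}
Choose $u_0^j\in L^1\cap L^\infty$ with $u_0^j\to u_0$ in $L^2$ and $\|u_0^j\|\le\|u_0\|$. The operator $A^{1/j}$ is bounded on $L^1$ and on $L^\infty$. Kruzhkov's theory \cite{Kr}, with a Picard iteration on the source in $C([0,T];L^1)$, therefore gives a global entropy solution $u^j$ of
$$u_t+n(u)_x=-A^{1/j}u,\qquad u(0)=u_0^j,$$
which is bounded on bounded time intervals. (For quadratic $n$, see also \cite[Theorem 2.1]{MX}.) This is \eqref{eq} with the kernel $K(\max(|x|,1/j))$, which satisfies Assumption \ref{a2} with the same constants. So \eqref{bounds} and Lemma \ref{DG}(a) hold uniformly in $j$. Also, $\p_tu^j$ is bounded in $L^\infty(0,\infty;H^{-2})$.

A subsequence thus converges weakly in $L^2$, locally uniformly in $t\ge0$, to a weakly continuous $u$ with $u(0)=u_0$. By Lemma \ref{DG}(a), the convergence is strong in $L^2_{loc}((0,\infty)\times\R)$, and we may assume that it holds a.e. The limit inherits \eqref{bounds} and the estimate of Lemma \ref{DG}(a). We pass to the limit in \eqref{ent2} with $\rho=\infty$ by dominated convergence: the integrand in $r$ is bounded by $Cr^{-15/16}$ for $r\le1$ and by $Ce^{-\beta r}$ for $r\ge1$. This proves \eqref{ent}. Finally, weak continuity and $\|u(t)\|\le\|u_0\|$ give strong continuity at $t=0$. \qed

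\section{Proof of Theorem \ref{crit}: the nonlinear stability of solitary waves}
Throughout this section, $\phi$ is as in Theorem \ref{crit} and satisfies (S1). We put
$$U=n'(\phi),\qquad p=\nu-U,\qquad \cY=\{\phi,\phi'\}^\perp\subset L^2.$$
Thus $\cl=p-L$ and $\inf p>0$. Constants may depend on $\phi$. We let $H^s_a$ be the space of those $f$ with $\cosh(ax)f\in H^s$, and $L^2_a=H^0_a$.

\subsection{The linearized operator}

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] If $f\in H^{-1}$ and $\cl f\in H^s$ with $|s|\le1$, then $f\in H^s$. In particular $\phi\in H^2$, and $\cl\phi''=U'\phi'$.
\item[(b)] There is $c_0>0$ such that $\dpr{\cl v}{v}\ge c_0\|v\|^2-C\dpr{v}{\phi}^2$ for all $v\perp\phi'$.
\item[(c)] If $0<a<\beta$ and $p(x)\ge\int K(\xi)\cosh(a\xi)\,d\xi$ for $|x|\ge X$, then $|\phi'(x)|\le\|\phi'\|_{L^\infty}e^{a(X-|x|)}$.
\item[(d)] For some $a\in(0,\beta/2)$, there is a $C^1$ curve $c\mapsto\phi_c\in H^2_a$ of even solitary waves of speed $c$, defined near $\nu$, with $\phi_\nu=\phi$ and $\p_c\phi_c|_{c=\nu}=-\cl^{-1}\phi$.
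\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $1/p-1/\nu\in H^1$, multiplication by $1/p$ is bounded on $H^s$ for $|s|\le1$. Now iterate the identity $f=p^{-1}(Lf+\cl f)$, gaining half a derivative each time. Apply this to $\cl\phi'=0$, and then differentiate that equation.

(b) Convolution with an $L^1$ function, composed with multiplication by a bounded function vanishing at infinity, is compact on $L^2$. So $\cl$ is a compact perturbation of $\sqrt p\,(1-L/\nu)\sqrt p\ge(1-1/\nu)\inf p$. By (S1), $\cl^{-1}\phi$ is a negative direction for $\cl$. Its orthogonal complement for the form $\dpr{\cl\cdot}{\cdot}$ is $\phi^\perp$. Hence the form is nonnegative on $\phi^\perp$ and vanishes there only on $\ker\cl$. By compactness it is coercive on $\cY$, and (b) follows.

(c) Let $E(x)=\|\phi'\|_{L^\infty}e^{a(X-|x|)}$. As $K\ge0$ is even, $LE\le E\int K\cosh(a\xi)\,d\xi$. Also $p|\phi'|\le L|\phi'|$. If $g=|\phi'|-E$ had a positive maximum, at $x_1$ say, then $|x_1|>X$ and $p(x_1)g(x_1)\le Lg(x_1)\le g(x_1)$. This is impossible because $p(x_1)>1$.

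(d) Since $\nu>1$, part (c) applies for small $a$. So $\phi$ and $\phi'$ decay exponentially. Convolution with $e^{\pm ax}K$ also gains half a derivative, because $(e^{\pm ax}-1)K\in W^{1,1}$. The argument of (a) then shows, for small $a$, that $\phi\in H^2_a$. As $U\in H^2$, it also shows that $f\in L^2_a$ and $\cl f\in H^2_a$ imply $f\in H^2_a$.

By (S1) and the proof of (b), $\cl$ is invertible on even $L^2$ functions. The operator $\cosh(ax)L\sech(ax)-L$ has norm $O(a)$ on $L^2$. So for small $a$, $\cl$ is invertible on even functions in $L^2_a$, and hence in $H^2_a$. The implicit function theorem in the latter space gives the curve.
\end{proof}

From now on $a$ is fixed as in (d).

\subsection{Orbital stability}
Let $u$ be an entropy solution with $\delta=\|u_0-\phi\|\le1$. By \eqref{bounds}, $|u|\le M$ for $t\ge\frac12$, with $M$ independent of $u$. Put $e(t)=\inf_y\|u(t)-\phi(\cdot-y)\|$. For regular $t_0$, the estimate \eqref{ws} gives
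\begin{equation}\label{step1}
e(t)\le C_1e(t_0),\qquad t_0\le t\le t_0+4.
\end{equation}
Now apply Corollary \ref{unif} to the same traveling wave that was used in \eqref{ws}. Two translates of $\phi$ which are close in $L^2$ are also close in $L^\infty$. So there is a nondecreasing function $\Theta$, independent of $u$ and $t_0$, with $\Theta(0+)=0$, such that for all $y$
\begin{equation}\label{step2}
\|u(t)-\phi(\cdot-y)\|_{L^\infty}\le\Theta\big(e(t_0)+\|u(t)-\phi(\cdot-y)\|\big),\qquad t_0+1\le t\le t_0+3.
\end{equation}
Fix $\nu_1$ with $\sup U<\nu_1<\nu$. The functional $\cF=\nu\cP-\cE$ satisfies
\begin{equation}\label{taylor}
\big|\cF(\phi+v)-\cF(\phi)-\tfrac12\dpr{\cl v}{v}\big|\le n_+\|v\|_{L^\infty}\|v\|^2.
\end{equation}

Choose regular times $0=t_0<t_1<\cdots$ with $1<t_{i+1}-t_i<\frac32$. We claim that there are $\delta_1>0$ and $C_2\ge C_1$, independent of $u$ and of $i\ge1$, such that
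\begin{equation}\label{induct}
e(t_0),\dots,e(t_i)\le\delta_1\ \text{ and }\ \delta\le\delta_1\quad\Longrightarrow\quad e(t_{i+1})\le C_2\delta.
\end{equation}
If $\delta_1$ is small, then \eqref{step1} and \eqref{step2} show that $n'(u)\le\nu_1$ for times in a neighborhood of $[t_1,t_{i+1}]$. Let $\mathcal D=\cP(u(t_1))-\cP(u(t_{i+1}))$ be the lost momentum. Then $0\le\mathcal D\le C\delta_1$. By Lemma \ref{ham}, and by \eqref{taylor} at time $t_1$,
\begin{equation}\label{gain}
\cF(u(t_{i+1}))+(\nu-\nu_1)\mathcal D\le\cF(u(t_1))\le\cF(\phi)+C\delta^2.
\end{equation}
Write $u(t_{i+1},\cdot+y)=\phi+v$, where $y$ minimizes $\|v\|$. Then $v\perp\phi'$ and $\|v\|\le C_1\delta_1$, and $\|v\|_{L^\infty}$ is small by \eqref{step2}. Moreover,
$$\dpr{v}{\phi}=\cP(u(t_{i+1}))-\cP(\phi)-\tfrac12\|v\|^2=O(\delta+\mathcal D+\|v\|^2).$$
Combining \eqref{taylor}, \eqref{gain} and Lemma \ref{basic}(b), we obtain
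$$\tfrac14c_0\|v\|^2+(\nu-\nu_1)\mathcal D\le C\big(\delta^2+\mathcal D^2+\|v\|^4\big).$$
For small $\delta_1$ the last two terms are absorbed on the left. This proves \eqref{induct}. If $C_2\delta\le\delta_1$, induction and \eqref{step1} give $e(t)\le C\delta$ for all $t\ge0$.

For $t\ge1$ we now choose $y(t)$ and $c(t)$ so that
\begin{equation}\label{orth}
v(t):=u(t,\cdot+y(t))-\phi_{c(t)}\quad\text{satisfies}\quad\dpr{v}{\phi'}=\dpr{v}{\phi_{c(t)}}=0.
\end{equation}
Near the orbit of $\phi$, the Jacobian of these conditions with respect to $(y,c)$ is close to the invertible matrix $\operatorname{diag}(\|\phi'\|^2,\dpr{\cl^{-1}\phi}{\phi})$. So they determine $y$ and $c$, with $\|v\|+|c-\nu|\le C\delta$. Since $u:[1,\infty)\to H^{-1}$ is Lipschitz, so are $y$ and $c$. By \eqref{step2}, for any given $d>0$ we can choose $\delta_0$ so that
\begin{equation}\label{d}
\|u(t,\cdot+y)-\phi\|_{L^\infty}+\|v\|_{L^\infty}+\|v\|+|c-\nu|\le d,\qquad t\ge1.
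\end{equation}
For $t<1$ put $y(t)=y(1)+\nu(t-1)$. By \eqref{ws}, $|y(1)-\nu|\le C\delta$, and (i) follows.

The same tools show that classical solutions near $\phi$ do break down. The idea of reversing time in a smoothing estimate is taken from \cite{MX}.

\begin{proposition}\label{break}
For each $d>0$ there is $\delta>0$ such that \eqref{eq} has no solution in $C([0,1];H^2)$ with $\|u_0-\phi\|\le\delta$ and $\|u_0-\phi\|_{L^\infty}\ge d$.
\end{proposition}

\begin{proof}
If $u$ were such a solution, then $u(1-t,\nu-x)$ would also solve \eqref{eq}. By Theorem \ref{exist}, it extends to an entropy solution $\tilde u$. Two applications of \eqref{ws} give $\|\tilde u(t)-\phi(\cdot-\nu t)\|\le C\delta$ for $0\le t\le2$. For small $\delta$, Corollary \ref{unif} at $t_0=1$ yields $\|u_0-\phi\|_{L^\infty}\le d/2$, a contradiction.
\end{proof}

\subsection{Finite rank corrections}
We assume (S2) for the rest of this section. The next lemma says that every compact quadratic form is almost a time derivative along the linearized flow. The duality argument is a familiar one in the study of ranges of derivations; compare \cite{Wil}.

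\begin{lemma}\label{rank}
Let $\mathcal C$ be a compact symmetric operator on $L^2$ and let $\alpha>0$. There are finitely many $\gamma_j\in\R$ and $b_j\in C_c^\infty(\R)$, with $b_j\perp\phi'$, such that
$$\Big|\dpr{\mathcal Cz}{z}+2\sum_j\gamma_j\dpr{z}{b_j}\dpr{z}{\cl b_j'}\Big|\le\alpha\|z\|^2,\qquad z\in\cY.$$
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(b), $(f,g):=\dpr{\cl f}{g}$ is an equivalent inner product on $\cY$. Let $\Pi$ be the $L^2$-orthogonal projection onto $(\phi')^\perp$. Define $\cA=\Pi\p_x\cl$ on the dense domain $\cY\cap H^1$. It takes values in $\cY$, and $(\cA f,g)=\dpr{\p_x\cl f}{\cl g}$ is antisymmetric.

Suppose that $g\in D(\cA^*)$. Then $f\mapsto\dpr{\p_x\cl f}{\cl g}$ is $L^2$-bounded on $\cY\cap H^1$, and hence on $H^1=(\cY\cap H^1)\oplus\spn\{\phi,\phi'\}$. So $\cl\p_x\cl g\in L^2$. Two applications of Lemma \ref{basic}(a) give $g\in H^1$. Thus $\cA$ is skew-adjoint.

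Next, the complexification of $\cA$ has no eigenvalues. If $\cA f=i\omega f$, then $\p_x\cl f+\theta\phi'=i\omega f$ for some scalar $\theta$. When $\omega\ne0$, (S2) applied to $f-\theta\phi'/(i\omega)$ shows that $f$ is a multiple of $\phi'$, so $f=0$. When $\omega=0$, we have $\cl f=-\theta\phi$, so $(f,f)=0$.

We claim that the forms $z\mapsto(z,f)(z,\cA f)$, with $f\in D(\cA)$, span a dense subspace of the compact symmetric forms on $\cY$. If not, the Hahn--Banach theorem provides a nonzero self-adjoint trace class operator $\Gamma$ on $\cY$ with $(\Gamma f,\cA f)=0$ for all $f\in D(\cA)$. Polarization gives $(\Gamma f,\cA g)=-(\Gamma\cA f,g)$ for $f,g\in D(\cA)$. Hence $\Gamma f\in D(\cA)$ and $\cA\Gamma f=\Gamma\cA f$. So $\Gamma$ commutes with $(1-\cA)^{-1}$. An eigenspace of $\Gamma$ with nonzero eigenvalue is finite dimensional and invariant under $(1-\cA)^{-1}$. Its complexification therefore contains an eigenvector of $\cA$, which is a contradiction.

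Finally, for $f\in D(\cA)$ the function $b=\cl f$ lies in $H^1\cap(\phi')^\perp$, and $(z,f)(z,\cA f)=\dpr{z}{b}\dpr{z}{\cl b'}$. It remains to approximate each $b$ in $H^1$ by test functions orthogonal to $\phi'$.
\end{proof}

\subsection{The virial estimate}
For $R\ge4/a$, and with $v$ as in \eqref{orth}, put
$$\varrho=\sech(x/R),\qquad\psi=R\tanh(x/R),\qquad z=\varrho v.$$
Note that $\psi'=\varrho^2\ge e^{-a|x|/2}$.

\begin{lemma}\label{virial}
If $R$ is large and $\delta_0$ is small, then $|\dot y-c|\le C\|z\|$ and $|\dot c|\le C\|z\|^2$ for a.e.\ $t\ge1$, and
$$\int_1^\infty\|z(t)\|^2\,dt<\infty.$$
\end{lemma}

\begin{proof}
We use \eqref{d}, with $d$ to be chosen last.

\emph{Step 1: the modulation equations.} Take $\bar u=\phi_{c(t)}(x-y(t))$, and view the functions $f,\fq,\fr$ of \eqref{rel} in the frame moving with $y(t)$. With $\cl_c=c-L-n'(\phi_c)$, we have
\begin{equation}\label{veq}
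f=(\dot y-c)\phi_c'-\dot c\,\p_c\phi_c,\qquad v_t=\p_x\big(\cl_cv-\fr+(\dot y-c)v\big)+f.
\end{equation}
Differentiate the conditions \eqref{orth}. Using parity and $\cl_c\phi_c'=0$, we get
\begin{align*}
(\dot y-c)\big(\dpr{\phi_c'}{\phi'}-\dpr{v}{\phi''}\big)&=\dpr{\cl_cv-\fr}{\phi''},\\
\dot c\,\dpr{\p_c\phi_c}{\phi_c-v}&=\dpr{\fr}{\phi_c'}-(\dot y-c)\dpr{v}{\phi_c'}.
\end{align*}
We have $|\fr|\le Cv^2$ and $\|\phi_c-\phi\|_{H^2_a}\le Cd$. With $g=U'\phi'/\|\phi'\|^2$, it follows that
\begin{equation}\label{mod}
\dot y-c=\dpr{v}{g}+O(d\|z\|),\qquad\dot c=O(\|z\|^2).
\end{equation}
For a fixed $b\in C_c^\infty$ with $b\perp\phi'$, \eqref{veq} and \eqref{mod} give
\begin{equation}\label{bdot}
\frac d{dt}\dpr{v}{b}=-\dpr{v}{\cl b'}+O(d\|z\|).
\end{equation}

\emph{Step 2: the virial identity.} Let $w=p\psi$, and apply \eqref{rel} with the weight $w(x-y(t))$. We have $|w'|+|w|e^{-a|x|}\le C\varrho^2$, and
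$$2\fq-\dot yv^2=-(p+O(d))v^2,\qquad 2\phi_c'\fr=\big(U'+O(de^{-a|x|})\big)v^2.$$
The factor $p$ in the weight is chosen so that $w'p+wU'=\varrho^2p^2$. Together with \eqref{mod}, this gives
\begin{equation}\label{vir}
\frac d{dt}\int wv^2\le-\dpr{\mathcal H_Rz}{z}+Cd\|z\|^2+CR\,\mu[1],
\end{equation}
where $\mathcal H_R$ is the symmetric operator defined by
$$\dpr{\mathcal H_Rz}{z}=\|pz\|^2-\dpr{\varrho^{-1}[A,\nu\psi-U\psi]\varrho^{-1}z}{z}-2\dpr{z}{g/\varrho}\dpr{z}{w\phi'/\varrho}.$$

\emph{Step 3: the limit $R\to\infty$.} By \eqref{comm}, $\varrho^{-1}[A,\psi]\varrho^{-1}$ is convolution with
\begin{equation}\label{JR}
J_R(x)=J(x)\frac{\sinh(x/R)}{x/R},
\end{equation}
and $J_R\to J$ in $L^1$. The kernel of $\varrho^{-1}[A,U\psi]\varrho^{-1}$ is
$$J(x-x')\cosh\frac xR\,\cosh\frac{x'}R\int_0^1(U\psi)'\big(x'+\theta(x-x')\big)\,d\theta.$$
It is bounded by $Ce^{-a|x|/4}J(x-x')e^{a|x-x'|/2}$, uniformly in $R$. By Schur's test, its part outside the set $\{|x|\le\ell,\ \ell^{-1}\le|x-x'|\le\ell\}$ has uniformly small operator norm when $\ell$ is large. On that set the kernel is bounded and converges uniformly as $R\to\infty$. So this operator converges in norm to a compact operator. The last term of $\mathcal H_R$ converges in norm to a form of finite rank.

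Write $\mathsf J$ for convolution with $J$, so $\|\mathsf J\|\le1$. As in Lemma \ref{basic}(b), $\nu\mathsf J-\nu^{-1}p\mathsf Jp$ is compact. We conclude that, in operator norm,
$$\mathcal H_R\to p(1-\nu^{-1}\mathsf J)p+\mathcal C\ \ge\ 4\alpha+\mathcal C,\qquad 4\alpha:=(1-\nu^{-1})\inf p^2>0,$$
where $\mathcal C$ is compact and symmetric.

\emph{Step 4: conclusion.} Take $\gamma_j$ and $b_j$ from Lemma \ref{rank}. They do not depend on $R$. For fixed $h\in L^2_a$,
$$|\dpr{v-z}{h}|\le\|(\varrho^{-1}-1)h\|\,\|z\|=o(1)\|z\|\qquad\text{as }R\to\infty.$$
We use this for $h=b_j,\ \cl b_j',\ \phi,\ \phi'$. In particular, by \eqref{orth}, the distance from $z$ to $\cY$ is at most $(o(1)+Cd)\|z\|$. Therefore
$$\dpr{\mathcal H_Rz}{z}+2\sum_j\gamma_j\dpr{v}{b_j}\dpr{v}{\cl b_j'}\ge(3\alpha-o(1)-Cd)\|z\|^2.$$
Fix $R$ large, and then $d$ small. By \eqref{bdot} and \eqref{vir},
$$\frac d{dt}\Big(\int wv^2+\sum_j\gamma_j\dpr{v}{b_j}^2\Big)\le-\alpha\|z\|^2+CR\,\mu[1].$$
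The quantity in parentheses is bounded and $\mu$ has finite mass. The lemma follows.
\end{proof}

\subsection{Asymptotic stability}
By Lemma \ref{virial}, $\dot c$ is integrable. So $c(t)\to c_+$, with $|c_+-\nu|\le C\delta$. Also $\dot y-c\in L^2(1,\infty)$, so $y(t)/t\to c_+$.

We finish with a monotonicity argument of the kind used in \cite{MM}. Fix $1<\sigma_1<\sigma_2<\sigma$, and choose $R_1$ with $\|J_{R_1}\|_{L^1}<\sigma_1$. In the original frame, let $\tilde v=u-\bar u$ and
$$w(t,x)=1+\tanh\frac{x-\sigma_1t-x_0}{R_1}.$$
The computation leading to \eqref{JR} gives $\dpr{[A,w]\tilde v}{\tilde v}\le\|J_{R_1}\|_{L^1}\int w_x\tilde v^2$. Also $2\fq\le(n'(\bar u)+Cd)\tilde v^2$. The terms of \eqref{rel} that contain $n'(\bar u)$, $\bar u_x$ or $f$ are $O(\|z\|^2)$, uniformly in $x_0$, and $\mu[w]\ge0$. Hence, if $d$ is small in terms of $\sigma_1$ and $R_1$,
$$\frac d{dt}\int w\tilde v^2\le\big(\|J_{R_1}\|_{L^1}+Cd-\sigma_1\big)\int w_x\tilde v^2+C\|z\|^2\le C\|z\|^2.$$
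For large $t$ we have $w\ge1$ on $\{x>\sigma_2t\}$. So for every regular $t_0>1$ and every $x_0$,
$$\limsup_{t\to\infty}\int_{x>\sigma_2t}\tilde v(t)^2\,dx\le\int w(t_0)\tilde v(t_0)^2\,dx+C\int_{t_0}^\infty\|z\|^2\,dt.$$
Let $x_0\to\infty$ and then $t_0\to\infty$. This shows that $\tilde v(t)\to0$ in $L^2(x>\sigma_2t)$. Since $\bar u$ is uniformly Lipschitz, Corollary \ref{unif} gives $\tilde v(t)\to0$ in $L^\infty(x>\sigma t)$. Finally, $\phi_{c(t)}\to\phi_{c_+}$ in $H^2$. This proves (ii), and with it Theorem \ref{crit}. \qed

\section{Proof of Theorem \ref{main}: the small Whitham waves}
For small $\ep$, the waves \eqref{small} satisfy $\max n'(\phi)<\nu$ and (S1). By Theorem \ref{crit}, it remains to verify (S2).

\subsection{The rescaled problem}
In the variable $\ep x$, the operator $\cl$ becomes $m_*\ep^2\cl^\ep$, where
$$\cl^\ep=1+M_\ep-U_\ep,\qquad M_\ep(k)=\frac{1-m(\ep k)}{m_*\ep^2},\qquad U_\ep=\frac{n'(\ep^2W_\ep)}{m_*\ep^2}.$$
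Here we use the same letter for a multiplier and its symbol. As $\ep\to0$, we have $M_\ep(k)\to k^2$ pointwise and $U_\ep\to U_0=3\sech^2(x/2)$ in $H^1$. Define also
$$G_\ep(k)=\big(kM_\ep(k)\big)'=\frac1{m_*\ep^2}\int J(x)\big(1-\cos(\ep kx)\big)\,dx.$$
Since $K$ and $J$ are even probability densities with finite second moments,
\begin{equation}\label{symb}
C^{-1}\min(k^2,\ep^{-2})\le M_\ep(k),\,G_\ep(k)\le Ck^2.
\end{equation}
In this section, constants are independent of $\ep$.

By Lemma \ref{basic}(a), $W_\ep'\in H^1$. The equation $(1+M_\ep)W_\ep'=U_\ep W_\ep'$ and \eqref{symb} give
$$\|W_\ep'\|_{H^1}\le C\|U_\ep W_\ep'\|+C\ep^2\|U_\ep\|_{H^1}\|W_\ep'\|_{H^1}.$$
So $W_\ep'$ is uniformly bounded in $H^1$, and hence in $L^\infty$. Choose $X_0$ so that $U_\ep\le\frac12$ for $|x|\ge X_0$ and all small $\ep$. Since $\int K\cosh(\ep\xi/2)\,d\xi=1+\frac14m_*\ep^2+O(\ep^4)$, Lemma \ref{basic}(c) applies with $a=\ep/2$ and $X=X_0/\ep$. It yields
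\begin{equation}\label{decay}
|W_\ep|+|W_\ep'|+|U_\ep|+|U_\ep'|\le Ce^{-|x|/2}.
\end{equation}

\subsection{Absence of embedded eigenvalues}
Suppose that (S2) fails along a sequence $\ep\to0$. An eigenfunction of $\p_x\cl^\ep$ with nonzero eigenvalue lies in $H^1$, by Lemma \ref{basic}(a). It is orthogonal to $W_\ep$ and is not a multiple of $W_\ep'$. Subtracting its component along $W_\ep'$ and normalizing, we obtain $f_\ep\in H^1$ with
\begin{equation}\label{eig}
\p_x\cl^\ep f_\ep+\theta_\ep W_\ep'=i\omega_\ep f_\ep,\qquad\omega_\ep\in\R,\qquad f_\ep\perp W_\ep,W_\ep',\qquad\|f_\ep\|=1.
\end{equation}
Pairing with $W_\ep'$ shows that $\theta_\ep=\dpr{f_\ep}{U_\ep'W_\ep'}/\|W_\ep'\|^2$.

Multiply \eqref{eig} by $R\tanh(x/R)\bar f_\ep$, integrate, and take real parts. By \eqref{comm} and dominated convergence we may let $R\to\infty$. The result is
$$1+\dpr{G_\ep f_\ep}{f_\ep}=\int(U_\ep-xU_\ep')|f_\ep|^2+2\operatorname{Re}\Big(\theta_\ep\int xW_\ep'\bar f_\ep\Big)\le C\int e^{-|x|/4}|f_\ep|^2,$$
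where the last step uses \eqref{decay}. By \eqref{symb}, the part of $f_\ep$ with frequencies $|k|>\ell$ has norm at most $C(\ell^{-1}+\ep)$. So a subsequence converges to some $f$, weakly in $L^2$ and strongly in $L^2_{loc}$. The same inequality shows that $f\ne0$. Clearly $f\perp W_0,W_0'$.

The numbers $\theta_\ep$ are bounded. Testing \eqref{eig} against a Schwartz function not orthogonal to $f$ shows that the $\omega_\ep$ are bounded too. Along a further subsequence, we obtain
$$\p_x\cl^0f+\theta W_0'=i\omega f,\qquad\cl^0=-\p_x^2+1-U_0,\qquad\omega\in\R.$$
This equation implies that $f\in H^s$ for every $s$. Since $\cl^0W_0'=0$, the function $h=\cl^0f$ satisfies $\cl^0h'=i\omega h$.

We now use the virial identity of Martel \cite{Mar}. With $T=\tanh(x/2)$ and $S=\sech(x/2)$, integration by parts gives
\begin{align*}
0=2\operatorname{Re}\int T\,\bar h\,\cl^0h'&=\int-3T'|h'|^2+\big(T'''-T'+(TU_0)'\big)|h|^2\\
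&=-\frac32\int S^2\Big(|h'|^2+\big(2-\tfrac52S^2\big)|h|^2\Big)=-\frac32\int S^2|h'+Th|^2.
\end{align*}
Thus $h$ is a multiple of $S^2$, that is, of $W_0$. It is classical that $\ker\cl^0=\spn\{W_0'\}$ and $\dpr{(\cl^0)^{-1}W_0}{W_0}=-\frac34\|W_0\|^2$; see \cite[Sections 2.2 and 3.3]{SW}. So $f$ is a linear combination of $(\cl^0)^{-1}W_0$ and $W_0'$, and the two orthogonality conditions force $f=0$. This contradiction proves (S2) for all small $\ep$, and Theorem \ref{main} follows. \qed

\appendix
\section{Proof of Lemma \ref{DG}}\label{app}
The function $-u(t,-x)$ is an entropy solution for the nonlinearity $n(-\,\cdot)$ and the kernel $-K$. It is therefore enough to treat the plus sign in (b). All squares are centered at $(t_0,x_0)$, and constants depend only on the quantities listed in the lemma.

\subsection{An interaction estimate}
Let $s'\le s$. We consider two cases together: $\lambda=-\infty$ with $\eta=u^2/2$, and $\lambda\ge-M$ with $\eta=(u-\lambda)_+^3/6$. In the first case take $q(0)=0$, and in the second take $q(\lambda)=0$. Put
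$$V=|B_{s'}\cap\{u>\lambda\}|,\qquad X(h)=X(h;s',\lambda)=\iint_{\Omega_h}|\Delta_hu|^4.$$
Here $\Omega_h$ is the set of $(t,x)$ such that both $(t,x)$ and $(t,x+h)$ lie in $B_{s'}$, and $u>\lambda$ at one of these points at least. Note that $|\Omega_h|\le2V$. For $a=u(t,x)$ and $b=u(t,x+h)$, define
\begin{equation}\label{D}
\begin{aligned}
D_h&=\Delta_hq(u)\,\Delta_hu-\Delta_h\eta(u)\,\Delta_hn(u)\\
&=\frac12\int_a^b\!\!\int_a^b\big(\eta'(\xi)-\eta'(\xi')\big)\big(n'(\xi)-n'(\xi')\big)\,d\xi\,d\xi'\ \ge0.
\end{aligned}
\end{equation}
We claim that, for $0<h\le\rho\le s'/8$,
\begin{equation}\label{inter}
\iint_{B_{s'-3\rho}}D_h\le C\frac{hV}\rho+C\int_0^\rho\Big(\min(r,h)V^{1/2}X(r)^{1/2}+hV^{1/4}X(r)^{3/4}\Big)\frac{dr}{r^{3/2}},
\end{equation}
and that the term with $X(r)^{3/4}$ is absent when $\eta=u^2/2$.

Let $0\le\zeta\le1$ be a cutoff which equals $1$ on $B_{s'-3\rho}$, vanishes outside $B_{s'-2\rho}$, and has $|\nabla\zeta|\le C/\rho$. Write $\Delta_h^*F=F(\cdot+h)-2F+F(\cdot-h)$ and
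$$\Psi(t,x)=\int_0^h\big[u(t,x+\xi)-u(t,x-\xi)\big]\,d\xi.$$
Then $|\Psi|\le2Mh$, $\Psi_x=\Delta_h^*u$, and $\Psi_t+A\Psi=-\Delta_h^*n(u)$. Since $A\Psi=L\Psi_x$ is bounded, $\Psi$ is Lipschitz. So $\varphi=\zeta\,(2Mh+\Psi)\ge0$ may be used in \eqref{ent2}. By \eqref{comm} and the bound on $A^\rho$,
$$\varphi_x=\zeta\Delta_h^*u+O(h/\rho),\qquad\varphi_t+A_\rho\varphi=-\zeta\Delta_h^*n(u)+O(h/\rho),\qquad\varphi A^\rho u=O(h/\rho).$$
All of these terms vanish outside $B_{s'}$, while $\eta$, $\eta'$ and $q$ vanish where $u\le\lambda$. Now use $\int F\Delta_h^*G=-\int\Delta_hF\Delta_hG$ and $|\Delta_h\zeta|\le Ch/\rho$. It follows that the left side of \eqref{ent2} equals $-\iint\zeta D_h+O(hV/\rho)$, and that the first term on the right is $O(hV/\rho)$.

In the last term of \eqref{ent2}, the integrand vanishes outside $\Omega_r$. Moreover,
$$|\varphi|\le Ch,\qquad|\Delta_r\varphi|\le C\min(r,h),\qquad|P_r|\le C|\Delta_ru|^2,\qquad|T_r|\le|\Delta_ru|^3.$$
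H\"older's inequality now gives \eqref{inter}.

\subsection{Proof of (a)}
For $\eta=u^2/2$, \eqref{D} gives $D_h\ge\frac{n_-}{12}|\Delta_hu|^4$. Take $\rho=s/16$ and $s'\ge s/2$. Then
$$X(h;s'-3\rho,-\infty)\le Ch+C\int_0^1\min(r,h)\,X(r;s',-\infty)^{1/2}\,\frac{dr}{r^{3/2}}.$$
This follows from \eqref{inter} when $h\le\rho$, and it is trivial otherwise. Start from $X(h;s,-\infty)\le C$. One application gives the bound $Ch^{1/2}$ on $B_{13s/16}$, and a second gives
\begin{equation}\label{besov}
X(h;s/2,-\infty)\le Ch^{3/4}.
\end{equation}
This proves (a). As explained after the statement of the lemma, \eqref{ent2} and hence \eqref{inter} are now justified for the cubic entropies too.

\subsection{Proof of (b)}
Taking $\delta<4s^2$, we may assume that $\lambda\ge-M$. For $j\ge0$ set
$$s_j=\tfrac s4(1+2^{-j}),\quad\rho_j=\tfrac13(s_j-s_{j+1}),\quad\lambda_j=\lambda+d(1-2^{-j}),\quad d_j=\lambda_{j+1}-\lambda_j,$$
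$$V_j=|B_{s_j}\cap\{u>\lambda_j\}|,\qquad Y_j=\sup_{h>0}h^{-3/4}X(h;s_j,\lambda_j),\qquad Z_j=V_j+Y_j.$$
The sequences $V_j$ and $Y_j$ are nonincreasing. We have $V_0\le\delta$, and $Z_0\le C$ by \eqref{besov}. At stage $j$ we use $s'=s_j$, $\rho=\rho_j$ and $\eta=(u-\lambda_j)_+^3/6$.

Suppose that $\max(a,b)>\lambda_{j+1}$. Then the interval between $a$ and $b$ contains a subinterval of length $\min(|b-a|,d_j/2)$ on which $\eta''\ge d_j/2$. Since $|b-a|\le2M$, \eqref{D} gives $|b-a|^4\le C^{j+1}D_h$. So for $h\le\rho_j$, \eqref{inter} yields
$$X(h;s_{j+1},\lambda_{j+1})\le C^{j+1}\big(hV_j+h^{7/8}V_j^{1/2}Y_j^{1/2}+hV_j^{1/4}Y_j^{3/4}\big).$$
Here we used $\int_0^\infty r^{-9/8}\min(r,h)\,dr=Ch^{7/8}$ and $\int_0^1r^{-15/16}\,dr<\infty$. For $h>\rho_j$, the left side is at most $CV_j$. Hence
\begin{equation}\label{rec1}
Z_{j+1}\le C^{j+1}V_j^{1/4}Z_j^{3/4}.
\end{equation}

Next, use \eqref{ent2} with $\varphi=\theta(t)\zeta$, where $\theta$ approximates the indicator function of $\{t<\tau\}$. The same bounds on $P_r$ and $T_r$ give, for a.e.\ $\tau$,
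$$\int\zeta\,\eta(u)(\tau,x)\,dx\le C^{j+1}\big(V_j+V_j^{1/4}Y_j^{3/4}\big).$$
So almost every time slice of $B_{s_{j+1}}\cap\{u>\lambda_{j+1}\}$ has length at most $\ell:=C_1^{j+1}Z_j$, for a suitable $C_1$. We claim that
\begin{equation}\label{rec2}
V_{j+2}\le C^{j+1}Z_j^{7/4}.
\end{equation}
We may assume that $Z_j>0$. If $2\ell>s_{j+1}-s_{j+2}$, then $Z_j\ge C^{-j-1}$, and \eqref{rec2} follows from $V_{j+2}\le Z_j$. Otherwise, consider a point $(t,x)\in B_{s_{j+2}}$ with $u(t,x)>\lambda_{j+2}$. For almost every such point, the set of $h\in(0,2\ell)$ with $u(t,x+h)\le\lambda_{j+1}$ has measure at least $\ell$. For these $h$ we have $|\Delta_hu|\ge d_{j+1}$. Therefore
$$\ell\,d_{j+1}^4V_{j+2}\le\int_0^{2\ell}X(h;s_j,\lambda_j)\,dh\le(2\ell)^{7/4}Y_j,$$
which again gives \eqref{rec2}.

Combining \eqref{rec1} and \eqref{rec2}, we arrive at
$$Z_1\le C\delta^{1/4},\qquad Z_{j+3}\le C^{j+1}Z_j^{7/16+3/4}=C^{j+1}Z_j^{19/16}.$$
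The exponent exceeds $1$, so $Z_{1+3i}\to0$ as $i\to\infty$ if $\delta$ is small enough. Thus $|B_{s/4}\cap\{u>\lambda+d\}|=0$. \qed

\end{document}
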